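\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\CP}{\mathbf{CP}^1}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Random Hurwitz coverings and\\ Brownian surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The genus $g$ part of the generating function of simple Hurwitz numbers,
with finitely many nonnegative couplings, defines a random ramified
covering of the Riemann sphere. We place its simple branch points
independently and uniformly, and pull back the round metric. For every
genus and every choice of couplings, this surface, rescaled by the fourth
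root of its degree, converges to the Brownian surface of genus $g$. The
same holds for its branching graph. The classical string equation of the
Hurwitz tau function is read as the equation of a critical branching
process. The main step is an estimate of distances in surfaces built from
this process. It is uniform in the boundary condition and in the order of
the trees, and therefore survives the addition of handles.
\end{abstract}

\section{Introduction}

Ramified coverings of $\CP$ have long been connected with two-dimensional
quantum gravity. Their numbers are Hodge integrals \cite{ELSV}, lead to
proofs of Witten's conjecture \cite{OP,KL}, and form a tau function of the
Toda hierarchy \cite{Okounkov}. Takasaki \cite{Takasaki} found the string
equations of this tau function and obtained the Lambert curve from their
classical limit. That this curve determines the numbers in all genera is
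the content of the topological recursion \cite{EMS,BDKS}.

All these results concern numbers, whereas gravity is a theory of random
metrics. Zvonkine \cite{Zvonkine} proposed the coverings themselves as a
model of gravity. Duchi, Poulalhon and Schaeffer \cite{DPS} raised the
question of their metric scaling limit, and Chapuy, Louf and Walsh
\cite{CLW} record the conjecture that Hurwitz maps of fixed genus converge
to Brownian surfaces.

We prove this convergence in every genus. Let $f:S_d\to\CP$ be a covering
of genus $g$ and degree $d$, drawn according to the generating function of
simple Hurwitz numbers with couplings $p_1,\dots,p_b\ge0$. Its simple
branch points are independent and uniform. Let $\rho$ be the distance
defined by the pull-back of the round metric. Then
\[
 \left(S_d,\ c\,d^{-1/4}\rho,\ \frac{\mathrm{area}}{4\pi d}\right)
 \longrightarrow \mathbf{S}_g \qquad (d\to\infty)
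\]
in law for the Gromov--Hausdorff--Prokhorov topology. Here $\mathbf{S}_g$
is the Brownian surface of genus $g$, and $c>0$ depends on the couplings
but not on $g$. The same statement holds for the branching graph of $f$.
For $b=1$ this is the Hurwitz map of \cite{CLW}, namely the graph of a
uniform transitive factorization of the identity into $2d-2+2g$
transpositions. The precise statement is Theorem \ref{thm:main}.

The space $\mathbf{S}_0$ was obtained as a limit of planar maps by Le Gall
\cite{LG13} and Miermont \cite{M13}. It is also a limit of hyperbolic
spheres with many cusps \cite{BC}. Positive genus, which is our main
concern, is much less developed. The only convergence theorem there that
we know of is that of Bettinelli and Miermont \cite{BM} for bipartite
quadrangulations.

Quadrangulations are encoded by labels that are exact distances. The
labels of a covering measure only an oriented winding, and the problem is
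to show that the true distance is asymptotically proportional to them.
Comparisons of this kind were made for planar triangulations and
quadrangulations by Curien and Le Gall \cite{CLG}, Carrance
\cite{Carrance} and Leh\'ericy \cite{Lehericy}, using stationary
half-plane models. We borrow their use of layers and subadditivity. Having
no stationary model, we take the worst case over all boundary conditions.
A shortcut under one boundary condition can then be transplanted to all
the others, and this would improve an optimal constant. This form of
contradiction is inspired by Gwynne and Miller \cite{GM}. The resulting
estimate holds for all orderings of the trees at once, which is what is
needed in the presence of handles.

The sections are arranged in the following way. Section 2 encodes
coverings by labelled graphs. Section 3 turns the string equation into a
branching process and finds the scaling limit of the labels. Section 4
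introduces surfaces built from forests and bounds their distances roughly.
Section 5 obtains the sharp constant. Section 6 transfers these estimates
to closed surfaces of genus $g$.

\section{Coverings and labelled graphs}

Throughout the paper, $C$ and $c$ denote positive constants that may
change from line to line. A quantity is \emph{negligible} in $k$ if it is
$O(k^{-A})$ for every $A$.

\subsection{Random coverings}

Let us fix $g\ge0$ and $p_1,\dots,p_b\ge0$ with $p_b>0$, and put $p_k=0$
for $k>b$. The degree $d$ tends to infinity through multiples of
$\gcd\{k:p_k>0\}$. We identify $\CP$ with the unit sphere, $\infty$ being
the north pole.

A connected covering $f:S\to\CP$ of genus $g$ and degree $d$, of type
$\mu$ over $\infty$ and simple elsewhere, has $r=d+\ell(\mu)+2g-2$ simple
branch points. Let $\mathrm{Hur}_g(\mu)$ be the number of these coverings
with given branch points, weighted by $1/|\mathrm{Aut}f|$. We choose $\mu$
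with probability proportional to
\[
 p_{\mu_1}p_{\mu_2}\cdots\,\mathrm{Hur}_g(\mu)/r!.
\]
These are the terms of genus $g$ and degree $d$ in the free energy
$\log Z[\boldsymbol t]$ of \cite{Takasaki}, with $p_k=kt_k$ and $\beta=1$.
We next choose $r$ independent uniform branch points, and then $f$ with
probability proportional to $1/|\mathrm{Aut}f|$. This defines $S_d$.

The monodromy of $f$ can be described as follows. A parallel close to the
north pole lifts to circles of lengths $\mu_1,\mu_2,\dots$, measured in
turns and oriented by decreasing longitude. Each simple critical point is
joined to poles of $f$ by two meridian arcs. They mark two points of equal
longitude on the circles, and we call this pair a \emph{link}. The lift of
a parallel changes circles at a link exactly when it passes south of the
critical point. The \emph{southern curves}, which change at every link,
all have length $1$. Conversely, a connected system of circles and links
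with this property, with a latitude for each link, defines a covering.

The \emph{branching graph} $\Gamma_d\subset S_d$ has the poles of $f$ as
vertices and the above pairs of meridian arcs as edges.

\subsection{Labelled graphs}

A \emph{node} of perimeter $k$ is an oriented circle of length $k$ with a
real function $H$, the \emph{height}, which has slope $-1$ apart from $k$
upward jumps of size $1$. The height of a jump is its lower value. An
\emph{edge} is a pair of points on nodes with equal heights. Every jump
and every edge carries a latitude. A \emph{contour} follows the nodes and
changes at each edge.

A \emph{labelled graph} of genus $g$ and degree $d$ consists of $\ell$
nodes of total perimeter $d$ and $\ell-1+2g$ edges, and is required to
have a single contour. Points of the contour are called \emph{times}. The
\emph{weight} of labelled graphs is the product of $p_k$ over the nodes,
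Lebesgue measure in the heights of the jumps and edges, and the law of the
latitude of a uniform point for each jump and edge. We ignore the null set
where two of these heights agree modulo $1$.

The next lemma is a continuous form of the bijection of \cite{DPS}, which
builds on \cite{BDG}.

\begin{lemma}\label{lem:bij}
Coverings with a point $o$ on their circles correspond bijectively to
labelled graphs modulo integer translation of $H$, the latitude of the
lowest jump being ignored. The point $o$ corresponds to the lowest jump.
The law of $S_d$ with a uniform point $o$ corresponds to the normalized
weight.
\end{lemma}

\begin{proof}
Given a labelled graph, take the nodes as circles with longitude $2\pi H$,
and the edges as links. Link each jump $a$ other than the lowest to its
\emph{return time} $a'$, the first later time at which the contour is back
at the height of $a$. There are $\ell-1+2g+d-1=r$ links. The southern
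curve issued from the top of $a$ follows the running minimum of $H$ and
closes up at $a'$ after length $1$. For the lowest jump the same holds
with $a'=a$. These $d$ curves exhaust the circles, so we obtain a covering
of genus $g$.

Consider routes that move forward on the circles and may cross links.
Along a route $H$ has slope $-1$ and never jumps down, and the running
minimum is a route without jumps. Hence $H_t-\min H$ is the length of the
shortest route from $t$ to $o$. This proves injectivity.

Conversely, given a pointed covering, define $H$ as this route length plus
the longitude of $o$ in turns. It has slope $-1$ and positive integer
jumps. At a link, both incoming values equal the smaller outgoing value.
Jumps therefore occur only at $o$ and at no more than one point of each
link. A southern curve has length $1$, so it contains exactly one jump, of
size $1$. Thus the circles are nodes. Declare the links without a jump to
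be edges.

Let $\{a,a'\}$ be a link with a jump at $a$. We claim that $a'$ is the
return time of $a$, and argue by downward induction on the height. The
southern curve from the top of $a$ descends to $a'$. It agrees with the
contour except at higher jumps, where by induction it skips an excursion
of the contour above the current height. The claim follows. Consequently
the lowest jump on any contour is $o$, and there is only one contour.

Both measures are locally Lebesgue measure in the same $r+1$ longitudes,
with the same remaining factors.
\end{proof}

A translation of $H$ only rotates the sphere, so we may normalize heights
freely. From now on we measure times and heights in units of $b$ turns.
Every node then has length in $[1/b,1]$, and the contour has length
$n=d/b$. We put $h=n^{1/4}$.

\subsection{Lunes, paths and descents}

The jumps, return times and edges cut the contour into intervals. The
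lifted meridians through one interval form a closed \emph{lune} of $S$,
whose area is proportional to the length of the interval. Its north pole
is determined by its node. Its south pole is determined by its southern
curve, which starts at the \emph{parent jump} $\sup\{s<t:H_s<H_t\}$, $t$
being any time of the lune. The height of a lune is the infimum of $H$ on
it.

Two lunes are \emph{adjacent} if they share a pole. All values of $H$ on
them then differ by at most $1$. Two lunes that meet are adjacent, or are
opposite at a critical point and adjacent to a third lune there. Every
piecewise smooth curve can thus be replaced, without increasing its
length, by a \emph{path}: a succession of arcs, possibly trivial, in lunes
of which each is adjacent to the next. The heights of a path are those of
its lunes.

We treat two notions of length together. The first is the spherical
length. For the second we allow only paths in the branching graph, and
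stretch each half-edge to length $\pi$. In both cases length is determined
by the lunes traversed and dominates the spherical length. Each point of a
path is within $\pi$ of the north pole of its lune, and the poles of
linked nodes are within $2\pi$ of each other. Nothing else about length is
used. We write $\rho(s,t)$ for the distance between the north poles of the
times $s$ and $t$, and use the same notation for nodes.

The \emph{descent} from $t$ follows the running minimum of $H$ after $t$.
Consecutive nodes on it are linked. The descents from $s$ and $t$ coincide
below the height $\min_{[s,t]}H$.

\section{Scaling limit of labelled graphs}

\subsection{String equation as a branching process}

For simple Hurwitz numbers, the classical string equations reduce to
\[
 \log u=\log Q+\sum_k p_k\frac{(ku)^k}{k!},
\]
see \cite[Section 6.4]{Takasaki} with $\beta=1$, $s=0$, $\bar t_1=-1$. We
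work at the critical point of this equation:
\[
 \sum_k kp_k\frac{(ku)^k}{k!}=1,\qquad
 \lambda=\sum_k p_k\frac{(ku)^k}{k!},\qquad Q=ue^{-\lambda}.
\]

A random \emph{tree planted at height} $y$ is defined recursively. Its
root node has perimeter $k$ with probability $p_k(ku)^k/(\lambda k!)$. It
has $k$ independent uniform jumps and an entrance point of height $y$.
Independent trees are planted on it at the points of a Poisson process of
rate $\lambda$ per turn. Latitudes are independent. The mean number of
children is $1$. We denote the law by $\PP^y$, put $\PP=\PP^0$, and write
$|T|$ for the length of the contour, which starts and ends at the
entrance.

Multiplying the factors shows that $\PP$ is $\lambda^{-1}Q^{d}$ times the
weight of labelled graphs of genus $0$ with a marked time. In particular,
$\PP$ is invariant under moving the root to a uniform time.

The intensity of the pair formed by a node and one of its children is a
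probability measure. Under it the perimeter is $k$ with probability
$kp_k(ku)^k/k!$, and the jumps, entrance and exit are uniform. We call
this a \emph{spine node}. Its height increment is symmetric and bounded by
$1$, with a bounded density that is bounded below near $0$. Expectations
of sums over ancestral lines are thus expectations for a random walk with
these steps.

Given the number of children, the displacement of each child is bounded
and centred, because $H$ has mean increment zero at each fixed position on
a node. The offspring law has exponential moments. Miermont's invariance
principle \cite[Theorems 1 and 3]{M08} therefore applies. A sequence of
independent trees converges to the Brownian forest with Brownian labels,
when time is scaled by $n$, generations and the number of trees by
$\sqrt n$, and heights by $h$. We may use contour time in place of
depth-first order. Indeed, perimeters obey the law of large numbers, and
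the contour retreats through $O(\log n)$ nodes between consecutive
entrances, with probability tending to $1$.

Let $X_a$ be the total length of the trees planted on an arc of length
$a$. Let $Y_t$ be the total length of their root nodes for an arc of
length $t$, so that $\EE Y_t=t$. Kemperman's formula and the local limit
theorem give
\begin{equation}\label{eq:kemp}
 \PP(a+X_a=n)=\frac an\,\PP(Y_n=n-a)
 \le C\frac{a}{n^{3/2}}e^{-ca^2/n}\le\frac{C}{a^2}.
\end{equation}
For $a\asymp\sqrt n$ in the appropriate lattice, the left side is
asymptotic to a multiple of a Brownian first-passage density. We also have
the usual tail $\PP(|T|>t)\asymp t^{-1/2}$.

For $z$ below the root, let $U_z$ consist of the nodes joined to the root
node by edges of height at least $z$, together with these edges. The ends
of the remaining edges on these nodes are the \emph{stubs} of $U_z$, and
their positions are regarded as part of $U_z$. Their heights lie in
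$(z-1,z)$. The trees planted at them are the \emph{exit trees} at level
$z$. Given $U_z$, they are independent with laws $\PP^y$. Let $L_k$ be
their number at level $-k$.

\begin{lemma}\label{lem:tree}
For $k\ge1$ and every event $A$,
\begin{equation}\label{eq:tilt}
 \EE L_k=1,\qquad \PP(L_k>0)\asymp k^{-2},\qquad
 \EE[L_k1_A]\le C\bigl(k^2\PP(A)\bigr)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
The first formula says that the walk passes below $-k$. For $R\ge k$, let
$L'$ count the stubs whose ancestral line stays below $R$. Gambler's ruin
gives $\EE(L_k-L')\le2k/R$. Decomposing pairs at their last common
ancestor bounds $\EE L'^2$ by $1$ plus a constant times the mean exit time
of the walk from $[-k,R]$. Thus $\EE L'^2\le CkR$, and
\[
 \EE[L_k1_A]\le C\sqrt{kR\,\PP(A)}+2k/R.
\]
Optimizing in $R$ proves the third formula. With $A=\{L_k>0\}$ it gives
the lower bound in the second. By the invariance principle, for small
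$\eps$ none of $\eps k^2$ independent trees reaches $-k$ with probability
at least $1/2$. This gives the upper bound.
\end{proof}

A tree with law $L_k\cdot\PP$ is said to be \emph{tilted at level} $-k$.
It consists of a chain of independent spine nodes, stopped at the first
edge below $-k$, with ordinary trees planted along it and at its end.

\subsection{Brownian surfaces}

A \emph{cubic scheme} is a ribbon graph of genus $g$ with one face, two
numbered leaves and all other vertices trivalent. It has $6g+1$ edges.
Choose a cubic scheme, edge lengths $\sigma_e$ and real vertex labels, the
first leaf having label $0$, with density proportional to
\begin{equation}\label{eq:scheme}
 q_{2\sigma}(1)\prod_e\sigma_e^{-1/2}e^{-\Delta_e^2/2\sigma_e},
 \qquad \sigma=\sum_e\sigma_e.
\end{equation}
Here $\Delta_e$ is the difference of labels along $e$, and $q_a$ is the
density of the time at which Brownian motion hits $-a$. Interpolate the
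labels by Brownian bridges. Let $B$ be a Brownian motion conditioned to
hit $-2\sigma$ first at time $1$. The excursions of $B-\inf B$ code real
trees. Plant them along the face at the positions $-\inf B$, and continue
the labels on them as Brownian motions.

The contour of the resulting space gives a label process $Z$ on $\RR/\ZZ$.
It is H\"older continuous of every exponent less than $1/4$. We write
$s\sim t$ when two times visit the same point. For a function $Z$ on a
circle put
\[
 D_Z(s,t)=Z_s+Z_t-2\max\Bigl(\inf_{[s,t]}Z,\ \inf_{[t,s]}Z\Bigr).
\]
Let $D^*$ be the largest pseudometric that is at most $D_Z$ and vanishes
on $\sim$. The quotient by $\{D^*=0\}$, with the image of Lebesgue
measure, is $\mathbf S_g$. The two leaves are just two uniform points of
it.

We use two known facts. First, up to a constant factor, $\mathbf S_g$ is
the Gromov--Hausdorff--Prokhorov limit of uniform bipartite
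quadrangulations of genus $g$, and $Z-\min Z$ is the limit of the
distances to a uniform vertex \cite{LG13,M13,Bettinelli,BM}.\footnote{In
\cite{BM} the limit is glued from pieces with geodesic sides. The glued
pseudometric is the largest one obeying certain constraints, all of which
$D^*$ obeys. It is also at most $D_Z$ and vanishes on $\sim$. Hence it
equals $D^*$.} Consequently, for independent uniform $V,V'$,
\begin{equation}\label{eq:reroot}
 D^*(V,V')\ \overset{\mathrm{law}}{=}\ Z_V-\min Z.
\end{equation}
Second, for $g=0$, every integer $j\ge1$ and every $\delta\in(0,1]$, one
has \cite[Lemma 6.1]{LG10}
\begin{equation}\label{eq:vol}
 \EE\bigl[\mathrm{Leb}\{t:Z_t-\min Z\le\eta\}^j\bigr]
 \le C_{j,\delta}\,\eta^{4j-\delta}.
\end{equation}

\subsection{Decomposition into core and trees}

Let $\PP_n$ be the law of the labelled graph of genus $g$ and length $n$,
with two independent uniform times $x,x'$ and $H_x=0$. We decompose it as
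in \cite{CMS,Bettinelli}. Repeated deletion of unmarked nodes of degree
one leaves the \emph{core}. Its unmarked nodes of degree two form
\emph{chains}, which are the edges of a ribbon graph called the
\emph{scheme}. Let $\omega$ record the scheme, the nodes at its vertices
with their heights and marked points, and the numbers $\sigma_e$ of nodes
in the chains.

Multiply the weight by $Q^d$. Summation over the trees on a core node of
perimeter $k$ replaces $Q^k$ by $Q^ke^{\lambda k}=u^k$. A chain node
thereby acquires the law of a spine node. The weight thus takes the form
\begin{equation}\label{eq:weight}
 \prod_e\varphi_{\sigma_e}(\Delta_e)\,d\omega\;\QQ_\omega,
\end{equation}
where $\varphi_j$ is the density of the walk after $j$ steps. Under the
probability $\QQ_\omega$ the chains are independent bridges, and carry a
Poisson family of independent trees. The law $\PP_n$ is the normalized
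restriction of (\ref{eq:weight}) to length $n$.

\begin{lemma}\label{lem:core}
The mass of (\ref{eq:weight}) at length $n$ is of order $n^{(5g-1)/2}$.
Under $\PP_n$, the scheme, the numbers $\sigma_e/\sqrt n$ and the heights
on the core divided by $h$ converge, up to constant factors, to their
counterparts in Section 3.2. Jointly, $H_{x+nt}/h\to\varsigma Z_t$
uniformly, with $\varsigma>0$ independent of $g$. In an almost sure
realization of this convergence, $\sim$ is generated by limits of pairs of
times lying on the same node.
\end{lemma}

\begin{proof}
By (\ref{eq:kemp}), the $\QQ_\omega$-probability of length $n$ is at most
$Cn^{-1}e^{-c\sigma^2/n}$. Integrate the heights along a spanning tree of
the scheme. Each of the other $2g$ chains contributes at most
$C(1+\sigma_e)^{-1/2}$; for $\sigma_e=0$ one integrates over the position
of an end of the edge. This bound is integrable on the scale $\sqrt n$,
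and a scheme with $E$ edges has mass $O(n^{-1+(E-g)/2})$. There are
finitely many schemes, and $E=6g+1$ is attained only by the cubic ones.

On cubic schemes the factors from the vertices are all the same, since the
two cyclic orders of three points on a node have equal weight. The two
sides of a spine node have equal mean length. The lengths of the sides of
a chain therefore grow linearly at equal rates, with exponentially small
deviations, which the bridge conditioning does not affect. The local limit
theorem, (\ref{eq:kemp}) and dominated convergence now give
(\ref{eq:scheme}) and the order of the mass. The bridges converge to
Brownian bridges.

Consider the trees on the first or the last fraction $1-\eps$ of the
contour of the core. By (\ref{eq:kemp}), their density with respect to
unconditioned trees is bounded, and converges to the corresponding density
for $B$, a continuous function of their total length. The invariance
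principle applies to both portions, hence to the whole forest.

The units agree. If $v$ is the offspring variance, a chain node carries on
average $v/2$ trees on each side. By \cite[Theorem 1]{M08}, generations
and the number of trees have scale factors $2/\sqrt v$ and $\sqrt v$. Thus
generations and chain lengths have the same scale. Heights have the same
variance per node on both.

Finally, the local minima of $B$ are distinct. Hence $\sim$ is generated
by the ends of excursions of $B$ above a level and by visits to the same
point of the scheme. The former are approximated by the two ends of a
discrete subtree. The latter are approximated, up to the former, by visits
to the same core node.
\end{proof}

\section{Surfaces built from forests}

\subsection{Forests and their rims}

A \emph{forest with threshold} $\theta$ is a sequence $F$ of trees planted
above $\theta$. It may be \emph{linear} (finite), bi-infinite or cyclic.
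We concatenate the contours and call the junctions \emph{gaps}. The
surface $S(F)$ consists of two kinds of lunes. The first are those whose
parent jump occurs earlier in their own tree. The second are those that
lie entirely below $\theta$ and have a parent jump in the concatenated
contour.

These lunes and their gluings are determined by $F$. If the trees occur in
this order in a larger forest or graph, and the contour stays above
$\theta$ between them, then $S(F)$ is part of the larger surface.

A time $t$ of a tree is \emph{exposed} if the contour of that tree stays
above $H_t-1$ either before $t$ or after $t$. A \emph{rim node} of $F$ is
a node with an exposed time and a point of height at least $\theta-2$.

A \emph{standard forest at level} $z$ consists of independent trees
planted at arbitrary given heights in $(z-1,z]$, with threshold $z-1$.
These heights are its boundary condition. Its rim nodes have heights in
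$[z-4,z+2]$, and belong to and are determined by $U_{z-5}$. For a standard
forest at level $0$ and $z\le-1$, the exit trees form a forest $F^z$ that
is standard at level $z$, conditionally on $U_z$.

\begin{lemma}\label{lem:geom}
(i) A step of a path between different trees cannot pass over a tree whose
minimum is below both lunes.

(ii) A path that starts on $U_z$ and has heights above $z+2$ stays on
$U_z$. The set of such paths is determined by $U_z$.

(iii) Let $F$ be formed by disjoint subtrees of a larger forest, in their
induced order, and let the contour outside them stay above the threshold
$\theta$ of $F$. A path that ends at height less than $\theta-1$ and is
not contained in $S(F)$ has a final part in $S(F)$ that starts on a rim
node.
\end{lemma}

\begin{proof}
Adjacent lunes on different nodes lie on one southern curve, and the
contour between them stays above the lower one. This gives (i). It also
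gives (ii), since the contour enters and leaves $U_z$ only at stubs.

For (iii), let $I'$ be the last lune outside $S(F)$ and $I$ the next one.
Then $I'$ has a point of height at least $\theta$. Either it lies outside
the trees of $F$, or it lies on the initial descent of one of them and is
exposed. If $I$ and $I'$ share a node, this node is therefore a rim node.
Otherwise they share a southern curve that begins before the tree of $I$
or ends after it. In both cases the times of $I$ are exposed.
\end{proof}

Until the end of Section 5.1, $F=(T_i)$ denotes a cyclic or bi-infinite
standard forest at level $0$. \emph{All estimates are uniform in its size
and boundary condition.}

\subsection{Length of descents}

\begin{lemma}\label{lem:desc}
(i) The number of nodes that the descent from a gap visits at heights in
$[z-1,z]$ has an exponential tail, uniformly in $z$.

(ii) The probability that a tree has length at most $k^{10}$, and that
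some descent of height $1$ in it visits more than $\log^2k$ nodes, is
negligible.
\end{lemma}

\begin{proof}
The nodes in (i) are entered at heights at most $z+1$, before the contour
passes below $z-1$. At each such entrance a fresh tree begins. With
probability at least $c$, the contour then descends by more than $2$
without a jump and with at most $C$ further entrances. Repeating this
trial after each failure proves (i).

A descent of height $1$ from any time on the root node visits only that
node and nodes on the initial descents of its subtrees, at heights in
$[-2,1]$. By (i), the number of all these nodes has an exponential tail.
Invariance under moving the root, and a union bound over at most $bk^{10}$
nodes, prove (ii).
\end{proof}

\subsection{A linear lower bound}

Critical points can be very close to each other, so even a linear lower
bound for distances needs proof.

Call a set of trees \emph{$\delta$-regular} if its latitudes are at least
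$\delta$ away from the poles, and the longitudes of its jumps and edges
differ by at least $\delta$ from each other and from those of the roots.
Given the genealogy and the perimeters, these longitudes are independent
and uniform. Trees of total length at most $\ell$ thus fail to be regular
with probability at most $C\ell^2\delta$.

Consider a path of length less than $c\delta^2$ whose lunes are bounded by
jumps and edges of a $\delta$-regular set. Either it stays within $\delta$
of a pole, and all its lunes share that pole. Or it stays $\delta/2$ away
from the poles, cannot cross a lune, and uses only the lunes around one
link. In both cases,
\begin{equation}\label{eq:two}
 \text{its first and last lunes are at most two steps apart.}
\end{equation}

\begin{lemma}\label{lem:window}
For large $k$, with probability at least $1-e^{-k}$, every path in $S(F)$
from $T_0$ with length at most $k$ and heights at least $-k-1$ stays
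within $k^{53}$ trees of $T_0$.
\end{lemma}

\begin{proof}
We may assume that $F$ has more than $2k^{53}$ trees. Divide those on each
side into $k^{50}$ blocks of $k^3$. Call a block good if it has length at
most $k^7$, is $k^{-20}$-regular, and contains ten trees that reach below
$-2k$. Blocks are independently good with probability tending to $1$. By
Lemma \ref{lem:geom}(i), a path crossing a good block travels from the
second to the ninth of these trees, in lunes bounded within the block. By
(\ref{eq:two}) this costs at least $ck^{-40}$. Outside an event of
probability $e^{-k}$, there are more than $k^{42}$ good blocks on each
side.
\end{proof}

Let $q(k,a)$ be the supremum over $F$ of the probability that a path in
$S(F)$ of length at most $ak$ leads from a rim node of $T_0$ to height at
most $-k$.

\begin{lemma}\label{lem:pos}
There is $a_0>0$ such that $q(k,a_0)\le\exp(-k^{1/4})$ for all large $k$.
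\end{lemma}

\begin{proof}
For fixed large $k$ we have $q(k,a)\to0$ as $a\to0$. Indeed, the lunes
within three steps of a rim node of $T_0$ are determined by the trees up
to the fifth one on each side that reaches below $-10$. Their total length
is tight, and (\ref{eq:two}) applies.

It is therefore enough to prove the following for large $k$ and $a\le1$.
If $q=q(k,a)\le\exp(-k^{1/4})$, then
\begin{equation}\label{eq:ren}
 q\bigl(k',a(1-2k^{-1/8})\bigr)\le\exp(-k'^{1/4})
 \qquad(k^2\le k'\le k^4).
\end{equation}
Iteration along $k,k^2,k^4,\dots$ then loses only a convergent product.

Put $m=\lfloor k'/(k+10)\rfloor-1$, $z_j=-j(k+10)$ and $W=k'^{53}$. Take a
path as in (\ref{eq:ren}), stopped when it first reaches $-k'$. For
$0\le j\le m$, its final part in $S(F^{z_j})$ starts on a rim node of a
tree $T^{(j)}$, where $F^0=F$ and $T^{(0)}=T_0$. Call a sequence of trees
admissible if each $T^{(j+1)}$ is an exit tree of one of the $2W+1$ trees
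nearest to $T^{(j)}$. The expected number of admissible sequences up to
index $j$ is at most $(2W+1)^j$. We apply Lemma \ref{lem:window}
conditionally on $U_{z_j}$ to the last tree of each. All our paths then
give admissible sequences, except with probability
\[
 m(2W+1)^me^{-k'}\le e^{-m}.
\]

Call $T^{(j)}$ cheap if the event defining $q(k,a)$ occurs for it in
$F^{z_j}$. This is determined by $U_{z_{j+1}}$. The parts of the path from
the rim at level $z_j$ to height $z_j-k$ are disjoint, so at least
$k^{-1/8}m$ of the trees with $j<m$ are cheap. By (\ref{eq:tilt}), the
conditional expectation of the number of successors of a tree, on the
event that it is cheap, is at most $CWk\,q^{1/3}$. The expected number of
admissible sequences with so many cheap trees is thus at most
\[
 2^m(CWk)^m\,q^{k^{-1/8}m/3}\le e^{-m}.
\]
Since $m\ge\sqrt{k'}/2$, this proves (\ref{eq:ren}).
\end{proof}

\section{The time constant}

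\subsection{Definition and upper bound}

Fix the gap between $T_0$ and $T_1$. Let $\xi_j$ be the node where its
descent reaches height $-j$. From $\xi_3$ on, the descent lies in $S(F)$.
For bi-infinite forests put
\[
 R_k=\rho_{S(F)}(\xi_3,\xi_{k+3}),\qquad \alpha(k)=\sup\EE R_k,
\]
the supremum being over all boundary conditions. Lemma \ref{lem:desc}
gives $\EE R_k^2\le Ck^2$. The node $\xi_{k+3}$ plays the role of $\xi_3$
in $F^{-k}$, and $S(F^{-k})\subset S(F)$. Hence $\alpha$ is subadditive,
and
\begin{equation}\label{eq:kappa}
 \kappa=\lim_k\frac{\alpha(k)}k=\inf_k\frac{\alpha(k)}k
\end{equation}
exists. Since $\xi_3$ is a rim node of a tree with tight index, Lemma
\ref{lem:pos} gives $\kappa\ge a_0>0$.

\begin{lemma}\label{lem:upper}
For every $\eps>0$ there is $M$ with the following property. Outside an
event negligible in $k$, each existing $\xi_j$ with $3\le j\le k$ is
joined to $\xi_3$ by a path in $S(F)$ with length at most
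$\kappa j+\eps k$ and heights at least $-j-M$.
\end{lemma}

\begin{proof}
Choose $K$ with $\alpha(K)+1\le(\kappa+\eps/3)K$. Let $Y'$ be $2\pi$ times
the number of nodes on the descent between heights $-3$ and $-K-3$. Let
$Y$ be the minimum of $Y'$ and the distance from $\xi_3$ to $\xi_{K+3}$
along paths in $S(T_{-M+1},\dots,T_M)$ with heights at least $-M$. If $F$
has fewer than $2M$ trees, put $Y=Y'$. For $M>K+4$, both variables are
determined by $U_{-M-3}$.

The variable $Y'$ has an exponential tail. By Lemmas \ref{lem:pos} and
\ref{lem:window}, paths of bounded length from $\xi_3$ have tight depth
and tight horizontal range, and so do their parent jumps. For bi-infinite
forests, therefore, $Y=R_K$ with probability tending to $1$ as
$M\to\infty$. A cyclic forest with at least $2M$ trees gives the same $Y$
as a bi-infinite extension of these $2M$ trees, provided one of
$T_1,\dots,T_M$ reaches $-K-4$. For large $M$ we thus have
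$\EE Y\le\alpha(K)+1$ whenever there are at least $2M$ trees.

Let $Y_i$ be this variable for $F^{-iK}$. Outside a negligible event, all
$Y_i'$ with $i\le k$ are at most $\log^2k$. Whenever $F^{-iK}$ has fewer
than $2M$ trees, the next forest is empty with conditional probability at
least $c$. We may therefore assume that at most $\log^2k$ of the nonempty
forests are this small. Split the other indices into residue classes
modulo $\lceil(M+3)/K\rceil$. Azuma's inequality applies in each class to
the variables truncated at $\log^2k$, and proves the claim.
\end{proof}

\subsection{Absence of shortcuts}

A \emph{$\delta$-shortcut} in a forest at level $z$ is a path of length at
most $(\kappa-\delta)k$ from a rim node to height at most $z-k$.

\begin{lemma}\label{lem:short}
Fix $\delta\in(0,\kappa)$, $B$ and $J$. Take at most $Bk^2$ independent
trees planted in $(-1,0]$, at most $J$ of them tilted at level $-3k$. The
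probability that some linear ordering of these trees has a
$\delta$-shortcut tends to $0$ as $k\to\infty$, uniformly in the heights
of the roots.
\end{lemma}

\begin{proof}
We may take $k$ to be an integer. Put $\eps=\delta/(10\kappa)$.

\emph{Reduction to finitely many trees.} A \emph{branch} is a tree planted
on a root node. Call it deep if it reaches below $-\eps k$. Given an
ordering, let $\calD$ be the forest of deep branches, with threshold
$-\eps k$. By Lemma \ref{lem:geom}(iii), a shortcut has a final part in
$S(\calD)$ that starts on a rim node of $\calD$. This is also true if it
lies entirely in $S(\calD)$, since an exposed time of a tree is exposed in
its branch.

Put $\nu=\int_{-2}^1\PP^y(\,\cdot\cap\{\text{deep}\})\,dy$. The $j$-th
factorial moment measure of the deep branches of an ordinary tree is at
most $C^j\nu^{\otimes j}$. A tilted tree has at least one deep branch. By
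(\ref{eq:tilt}) and Markov's inequality, its density is at most $wk^2$
outside an event of tilted probability $Cw^{-1/3}$. Discard these events,
with $w$ large. The expected number of orderings in which the deep
branches form an $N$-tuple in a given set $\calA$ is then at most
$C_{N,B,J,w}\,(k^2\nu)^{\otimes N}(\calA)$. By Lemma \ref{lem:tree}, the
number of deep branches is tight, and for large $A$ they all stay above
$-Ak$ with probability close to $1$.

Fix $N$ and $A$. Let $\calA$ be the set of $N$-tuples of deep trees that
stay above $-Ak$ and carry a path of length at most $(\kappa-\delta)k$
from a rim node $v$ to height at most $-k$. It suffices to prove
\begin{equation}\label{eq:A}
 (k^2\nu)^{\otimes N}(\calA)\to0.
\end{equation}
Suppose instead that this quantity is at least $\gamma>0$ along a
subsequence. After decreasing $\gamma$, we may fix the index $j$ of the
tree containing $v$, and the side, before or after, on which a time $t$ of
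$v$ is exposed.

\emph{Transplantation.} Translate $\calA$, $\nu$ and the definition of
deep down by $8$. Let $F$ be any bi-infinite standard forest. For a
suitable constant $m$, a tree of $F$ begins with $m$ nodes having one
child each, and the last of these children has a height whose density is
at least $c$ on $[-10,-7]$. A tree is deep with probability at most
$C(\eps k)^{-2}$. Conditionally on being deep, it therefore consists of
such a chain followed by a tree whose distribution dominates
$c\eps^2k^2\nu$.

Take $N$ consecutive deep trees of $F$, placed so that the distinguished
gap is next to the $j$-th of them, on the exposed side. Given their
indices they are independent. With probability at least
$\gamma'=\gamma(c\eps^2)^N$, the trees that follow their chains form an
element $\calD$ of $\calA$. The contour stays above the threshold between
these trees, so $S(\calD)\subset S(F)$. Note that $\gamma'$ does not
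depend on the boundary condition.

\emph{Improvement of the constant.} With probability tending to $1$, the
trees of $F$ up to these $N$ deep ones have total length at most $k^{10}$.
By a union bound we may assume that all descents of height $1$ starting in
them visit $O(\log^2k)$ nodes. We may also assume that the conclusion of
Lemma \ref{lem:upper} holds, with error $o(k)$, for all gaps of $F$ and of
$F^{-k}$ among them. Put $k^*=(A+1)k$, and suppose that the
transplantation occurs.

We have $H_t\le-6$, so the descent from $t$ lies in $S(F)$. Within a
bounded height it joins the descent from a gap next to its tree. That
descent joins the distinguished one above $-\eps k-O(1)$. Therefore
\[
 \rho(\xi_3,v)\le3\kappa\eps k+o(k).
\]
The path from $v$ passes through a rim node $v'$ of $F^{-k}$. The descent
from an exposed time of $v'$ joins, within a bounded height, the descent
from a gap of $F^{-k}$. The latter joins the distinguished descent above
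$-Ak-9$. Therefore
\[
 \rho(v',\xi_{k^*+3})\le\kappa(k^*-k)+o(k).
\]
Adding $\rho(v,v')\le(\kappa-\delta)k+O(1)$, we find that
$R_{k^*}\le\kappa k^*-\delta k/2$ with probability at least $\gamma'/2$.

On the other hand, $\EE(R_{k^*}-\kappa k^*)_+=o(k)$ by Lemma
\ref{lem:upper} and the second moment bound. Both statements are uniform
in the boundary condition. Thus $\alpha(k^*)<\kappa k^*$ for some $k$,
contrary to (\ref{eq:kappa}). This proves (\ref{eq:A}).
\end{proof}

\section{Scaling limit of coverings}

\subsection{Uniform bounds}

Let us return to $\PP_n$. For $z\le-1$ define $U_z$ and its stubs as
before, with the node of $x$ as the root node. It is now a ribbon graph,
and each of its boundary components carries a cyclic sequence of stubs.

Call an interval $[z',z]$ of length at least $1$ \emph{tame} if $U_{z'}$
and $U_z$ have the same first Betti number. Then $U_{z'}$ is obtained by
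attaching a tree to each stub of $U_z$. Each boundary component thus gives
a cyclic forest at level $z$, known down to level $z'$. Above $z'+2$, the
descent from $x$ follows the descent from a gap in one of these forests.

The proof of Lemma \ref{lem:geom} applies without change. Suppose that
$z-k\ge z'+4$ and $k>2$, and stop a path from $x$ when it first reaches
$z-k$. It has a final part in the surface of one of these cyclic forests,
starting on a rim node. We call this its \emph{crossing} of $[z-k,z]$.
Crossings of intervals that are at least $3$ apart are disjoint.

\begin{lemma}\label{lem:unif}
For every $\eps>0$, with probability tending to $1$, all times $s,t$
satisfy
\[
 a_0(H_s-H_t)-\eps h\ \le\ \rho(s,t)\ \le\ \kappa D_H(s,t)+\eps h.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:core} we may assume that the range of $H$ is at most
$Ah$, with $A$ fixed and large. Let $T$ be the maximal spanning tree for
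the heights of the edges, rooted at $x$. Its sets $U_z$ have the same
nodes as those of the graph. The choices of each of the $2g$ other edges
have measure at most $Cn^2$. By Lemma \ref{lem:core}, the law of $T$ is
therefore at most $n^C\PP$, and events negligible under $\PP$ remain
negligible.

For a tame interval $[z',z]$, each of the cyclic forests consists, down to
$z'$, of at most $4g+1$ runs of consecutive exit trees of $T$. Given the
part of $T$ above an integer level $z$, there are at most $n^C$ ways to
form a cyclic forest from such runs and to select a gap or a tree in it.
Under $\PP$ each of these forests is standard. We may thus assume that the
conclusion of Lemma \ref{lem:upper} holds for all of them at scale $Ah$,
and that of Lemma \ref{lem:pos} at all depths exceeding $\sqrt h$. A
descent in the graph is a concatenation of at most $4g+1$ descents in $T$.
By Lemma \ref{lem:desc} it costs $O(\log^2n)$ per unit of height.

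The Betti number changes at most $2g$ times. Apart from a set of bounded
length, the range of heights below $0$ is hence covered by at most $2g+1$
tame intervals, with the margins required above. Add the estimates over
these intervals. Outside a negligible event, we obtain the lower bound for
$s=x$. We also obtain $\rho(x,t)\le\kappa(H_x-H_t)+\eps h/3$ for all $t$
on the descent from $x$.

Since $x$ is uniform, the starting times for which these bounds fail have
measure less than $n^{-4}$, with probability tending to $1$. The
longitudes of the branch points are independent and uniform, so all lunes
have duration at least $n^{-3}$ with probability tending to $1$. Every
lune then contains a good starting time. The merging of descents gives the
upper bound.
\end{proof}

\subsection{Absence of bottlenecks}

Lemma \ref{lem:short} concerns linear forests. We must still exclude short
paths that wind around a cyclic one.

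Let $k=\eta K$, and let $T$ be a tree planted in $(-1,0]$. Let
$D_1,\dots,D_m$ be its exit trees at level $-K$ that reach below $-K-2k$.
Call $T$ \emph{wide} if $m\ge5$ and the following holds in the surface of
the linear forest of all its exit trees at level $-K$: no path with length
at most $\kappa k$ and heights at least $-K-k-1$ joins
$D_{\lceil m/2\rceil}$ to $D_2$ or to $D_m$.

\begin{lemma}\label{lem:wide}
A tree tilted at level $-K-3k$ is wide with probability tending to $1$,
as $K\to\infty$ and then $\eta\to0$.
\end{lemma}

\begin{proof}
The tilted probability of $L_K\le\eps K^2$ is at most
$\eps K^2\PP(L_K>0)\le C\eps$. Given $U_{-K}$, all exit trees but one are
ordinary. Hence $m\ge3/\eta$ with probability tending to $1$. Likewise
$|T|\ge K^4/M$ with probability close to $1$ when $M$ is large, and
(\ref{eq:tilt}) gives the same for $|T|\le MK^4$.

Now $\PP(|T|\ge K^4/M)\le C_MK^{-2}$. By (\ref{eq:tilt}) again, it
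suffices to work with the genus zero laws $\PP_n$ for
$K^4/M\le n\le MK^4$. We must show that, with probability tending to $1$,
no path as in the definition meets $1/\eta$ of the trees $D_i$.

By Lemma \ref{lem:core} and the H\"older continuity of $Z$, we may assume
that $H$ oscillates by at most $k/2$ on every time interval of length
$\eta^{4.1}K^4$. Suppose that the path meets $D_i$. The interval of this
length, starting from the lune met and directed toward the minimum of
$D_i$, lies within $D_i$. By Lemma \ref{lem:unif}, its times are within
$\kappa k+o(K)$ of the path. If $1/\eta$ trees are met, some ball of
radius $3\kappa k$ thus contains a set of times of measure
$\eta^{3.1}K^4$.

Given the covering, the point $o$ is uniform by Lemma \ref{lem:bij}. It
falls in this ball with probability at least $\eta^{3.1}/M$. In that case
the lower bound of Lemma \ref{lem:unif} shows that
$\{t:H_t\le\min H+Ck\}$ has measure at least $\eta^{3.1}K^4$. By Lemma
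\ref{lem:core} and (\ref{eq:vol}), the upper limit of the probability of
this event is $O(\eta^{10})$. Such a ball therefore exists with limiting
probability $O(\eta^{6})$.
\end{proof}

\subsection{Sharp lower bound}

\begin{lemma}\label{lem:lower}
Under $\PP_n$, $h^{-1}\bigl(\kappa(H_x-H_{x'})-\rho(x,x')\bigr)_+$ tends
to $0$ in probability.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. By Lemma \ref{lem:core} there is $M$ such that the
following event $G$ has probability at least $1-\delta$ for large $n$. The
scheme is cubic, all $\sigma_e/\sqrt n$ lie in $[1/M,M]$, and $|H|\le Mh$.
Moreover, the height oscillates by less than $\delta h/4$ on any
$\sqrt n/M$ consecutive nodes of a chain. Put $K=\delta h/4$ and
$k=\eta K$, where $\eta<1/3$.

The \emph{critical heights} are those of the vertices of the scheme and
the minima along the chains. Their number is bounded in terms of $g$. Call
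a level $z\in(H_{x'},0)$ \emph{regular} if it is at least $\delta h$ away
from them. Then $U_{z+K}$ and $U_{z-3k}$ contain the same vertices of the
scheme and the same complete chains, so $[z-3k,z+K]$ is tame. Some chain
is only partly explored, because $x'$ has not been reached. On $G$, every
such chain has at least $\sqrt n/M$ nodes outside $U_{z-3k}$, namely those
near its minimum.

\emph{Comparison with independent trees.} Fix $z$ and $\omega$. Define
$\widehat\QQ_\omega$ by sampling $U_{z+K}$ under $\QQ_\omega$ and planting
independent trees at its stubs. Those at the stubs in the core, at most
$12g+2$ in number, are tilted at level $z-3k$. We claim that every event
$E$ determined by $U_{z-3k}$ satisfies
\begin{equation}\label{eq:dom}
 \PP_n(E,\ G,\ z\text{ regular}\mid\omega)\le C_M\widehat\QQ_\omega(E).
\end{equation}
Indeed, given $U_{z+K}$ under $\QQ_\omega$, the unexplored part of a chain
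is a bridge with $\sigma'$ steps and increment $\Delta'$. Exploration down
to $z-3k$ leaves $\sigma''$ steps and increment $\Delta''$. Its density
with respect to free walks is
$\varphi_{\sigma''}(\Delta'')/\varphi_{\sigma'}(\Delta')$. This is at most
$C_M$, since $\sqrt n/M\le\sigma''\le\sigma'\le M\sqrt n$ and
$|\Delta'|\le2Mh$. A free walk with its trees is a tilted tree.

It remains to condition on the length. Given the core and $U_{z-3k}$, the
trees on the unexplored chain nodes are still free. By (\ref{eq:kemp}) the
length then equals $n$ with probability at most $C_M/n$. Its unconditional
$\QQ_\omega$-probability is at least $c_M/n$. This proves (\ref{eq:dom}).

\emph{Most levels are good.} Call $z$ bad in either of two cases. The
first is that a tree at a core stub of $U_{z+K}$ fails to be wide, where
only paths on $U_{z-3k}$ are considered. The second is that some linear
ordering of the exit trees at level $z$ has a $(\delta/M)$-shortcut. Both
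events are determined by $U_{z-3k}$.

Under $\widehat\QQ_\omega$, the number of stubs of $U_z$ divided by
$\sqrt n$ is tight. For the ordinary trees this follows from $\EE L=1$,
and for the tilted ones from (\ref{eq:tilt}). Given $U_z$ and its core
stubs, the exit trees are independent and at most $12g+2$ are tilted.
Lemmas \ref{lem:wide} and \ref{lem:short}, together with (\ref{eq:dom}),
give
\begin{equation}\label{eq:bad}
 \lim_{\eta\to0}\limsup_{n\to\infty}\ \sup_z\
 \PP_n(G,\ z\text{ regular and bad})=0.
\end{equation}

\emph{Good levels are costly.} Let $z$ be regular and not bad. Suppose
that a crossing of $[z-k,z]$ has length at most $(\kappa-\delta/M)k$.
Every boundary component of $U_z$ has a core stub. Otherwise that
component and its trees would form a whole contour, which would miss $x'$.
The cyclic forest of the crossing therefore contains the trees
$D_1,\dots,D_m$ of a wide tree.

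If the crossing meets $D_{\lceil m/2\rceil}$, it stays between $D_2$ and
$D_m$, and we cut the cycle just before $D_1$. If it does not, we cut just
before $D_{\lceil m/2\rceil}$. By Lemma \ref{lem:geom}(i), the crossing is
in both cases a shortcut in a linear ordering. This is a contradiction.

Finally, let $z$ run through $(k+10)\ZZ$. The crossings made by a path
from $x$ to $x'$ are disjoint. The irregular levels account for a height
at most $C\delta h$, with $C$ depending only on $g$. There are at most
$Mh/k$ levels, so by (\ref{eq:bad}) the bad ones account for an expected
height at most $\delta^2h$ if $\eta$ is small and $n$ is large. With
probability at least $1-2\delta$ we obtain
\[
 \rho(x,x')\ge\kappa(H_x-H_{x'})-C\delta h.
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Identification of the limit}

We can now conclude by Le Gall's re-rooting argument
\cite[Section 8]{LG13}.

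\begin{theorem}\label{thm:main}
Let $p_1,\dots,p_b\ge0$ with $p_b>0$. There are constants $c_1,c_2>0$,
depending only on these couplings, with the following property. For every
$g\ge0$, as $d\to\infty$ through multiples of $\gcd\{k:p_k>0\}$,
\[
 \Bigl(S_d,\ c_1d^{-1/4}\rho,\ \frac{\mathrm{area}}{4\pi d}\Bigr)
 \longrightarrow\mathbf S_g,
 \qquad
 \bigl(\Gamma_d,\ c_2d^{-1/4}\rho_{\mathrm{gr}},\ m_d\bigr)
 \longrightarrow\mathbf S_g
\]
jointly in law, with the same limit, for the Gromov--Hausdorff--Prokhorov
topology. Here $\rho$ is the distance of the pulled-back round metric,
$\rho_{\mathrm{gr}}$ is the graph distance, and $m_d$ gives mass $k/d$ to
a pole of order $k$.
\end{theorem}

\begin{proof}
Consider either notion of length, with its own constant $\kappa$, and put
\[
 \rho_n(s,t)=\frac{\rho(x+ns,x+nt)}{\kappa\varsigma h}.
\]
By Lemmas \ref{lem:core} and \ref{lem:unif}, these functions are
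asymptotically equicontinuous. Along a subsequence they converge in law,
jointly with the data of Lemma \ref{lem:core}, to a continuous
pseudometric $D\le D_Z$. Times on the same node are at distance $0$, so
$D$ vanishes on $\sim$. Hence $D\le D^*$.

Lemma \ref{lem:lower} gives $D(s,t)\ge Z_s-Z_t$ for almost all pairs, and
by continuity for all pairs. If $s_*$ minimizes $Z$, it follows that
$D(s_*,t)=Z_t-\min Z$. The lowest jump is a uniform point given the
covering, by Lemma \ref{lem:bij}. For independent uniform $V,V'$, we
deduce from (\ref{eq:reroot}) that
\[
 D(V,V')\ \overset{\mathrm{law}}{=}\ Z_V-\min Z\
 \overset{\mathrm{law}}{=}\ D^*(V,V').
\]
Together with $D\le D^*$, this forces $D=D^*$ almost everywhere, and by
continuity everywhere.

Thus $\rho_n\to D^*$ uniformly along the whole sequence, jointly for both
notions of length. Every point of a lune is within $\pi$ of its north
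pole, and the area of a lune is proportional to its duration. Uniform
convergence of $\rho_n$ therefore implies the stated convergence.
\end{proof}

Let us indicate the limits of this result. The constants $c_1$ and $c_2$
come from (\ref{eq:kappa}) and are not explicit. The full double Hurwitz
tau function, with a second arbitrary fibre, leads to a branching process
with several types and is not treated here. Finally, the theorem concerns
the metric and the area of $S_d$. It does not determine the limit law of
the complex structure in the moduli space of curves.

\end{document}
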